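# The ρ–invariant, Maslov index, and Casson invariants for compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Generalizations of Casson's invariant have been constructed for various special structure groups, mostly on homology spheres. We construct one for every compact connected Lie group $G$ and every closed oriented 3–manifold. The correction terms at reducible representations are given by a closed formula in the Atiyah–Patodi–Singer $\rho$–invariants of the adjoint bundle. The main ingredients are the Kirk–Lesch splitting formula for the $\rho$–invariant and a count of torus–invariant Lagrangian intersections whose Maslov indices are allowed to be real.

For simply connected $G$ and first Betti number at least two we then evaluate the invariant. Up to sign it is the Lescop invariant raised to the rank of $G$, as predicted by quantum field theory.

## 1. Introduction

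Casson's invariant of a homology sphere is a signed count of irreducible $SU(2)$ representations [AM]. For a larger group, or a manifold with homology, the count depends on the perturbation used to define it, because irreducible points can be absorbed into reducible ones. These events are recorded by a Maslov index, or equivalently by a spectral flow. The search for a correction term was one of the motives for the splitting formulas for spectral flow and the $\eta$–invariant in [CLM3], [N] and [KL].

The correction was found by Walker for $SU(2)$ and rational homology spheres [Wal], and by Curtis for some related groups [Cu]. Lescop extended Walker's invariant to all closed 3–manifolds by a surgery formula [L]. Cappell, Lee and Miller announced a construction for $SU(n)$ [CLM1]. Using the gauge theoretic approach of Taubes [Ta], Boden and Herald treated $SU(3)$ and integral homology spheres [BH]; see also [BHK]. The closest earlier work is that of Bai and Zhang [BZ]. They proved by equivariant Cerf theory that correction terms exist for $SU(n)$ on integral homology spheres, and computed them for $n=4$. Bai translated their count into Lagrangian intersections [B].

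In this article we remove the restrictions on the group and on the manifold, and we give the correction explicitly.

Let $G$ be a compact connected Lie group and $Y$ a closed connected oriented 3–manifold. A Heegaard splitting presents $\operatorname{Hom}(\pi_1Y,G)$ as the intersection of two invariant Lagrangian submanifolds of a Hamiltonian $G$–manifold. After a small invariant perturbation the intersection consists of finitely many nondegenerate orbits $O\cong G/H$. Each has a sign $\varepsilon(O)$ and real numbers $\rho_w(O)$, indexed by the pairs $\pm w$ of nonzero weights of a maximal torus of $H$. If no perturbation is needed, $\rho_w(O)$ is the $\rho$–invariant of the weight $w$ summand of the flat adjoint bundle. In general it is the $\rho$–invariant at a nearby representation, corrected by a Maslov index.

Introduce commuting variables $x_w=x_{-w}$. Let $\int_H$ be the linear functional which sends $x_{w_1}\cdots x_{w_d}$ to $1/|\det(w_1,\dots,w_d)|$ if $d=\operatorname{rank}H$ and the $w_i$ are independent, and sends all other monomials to zero. The determinant is taken in the weight lattice. Put

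$$D_H=|\pi_0H|\sum_{u\in W_H}\exp\Big(\tfrac12\sum_{\alpha>0}\operatorname{sign}(u\alpha)\,x_\alpha\Big),\tag{1.1}$$

where the Weyl group and the roots are those of the identity component $H^\circ$. Our first result is the following. (See Theorem 4.3.)

**Theorem A.** *The number*

$$\lambda_G(Y)=\sum_{O\cong G/H}\varepsilon(O)\int_H\frac{\exp\big(\frac12\sum_{\pm w}\rho_w(O)\,x_w\big)}{D_H}$$

*is independent of the perturbation and of the Heegaard splitting.*

An orbit with finite stabilizer contributes $\pm1/|H|$, so this is a corrected count of irreducible representations. For $SU(n)$, a nondegenerate sum $\alpha_1\oplus\dots\oplus\alpha_m$ of distinct irreducible representations contributes

$$\frac{\varepsilon}{n}\sum_{\text{trees on }\{1,\dots,m\}}\ \prod_{\text{edges }ij}\tfrac12\,\rho(Y,\alpha_i\otimes\bar\alpha_j).\tag{1.2}$$

The invariant can be evaluated even when the representation variety is highly singular. Suppose $b_1(Y)\ge2$. Let $\Delta(z)$ be the order of the first homology of the infinite cyclic cover associated with a primitive class in $H^1(Y;\mathbb Z)$. It is divisible by $(z-1)^2$, and we put

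$$\ell(Y)=\Big|\frac{\Delta(z)}{(z-1)^2}\Big|_{z=1}.$$

This is the absolute value of Lescop's invariant [L], [Tu]. It vanishes if $b_1>3$. If $b_1=3$ it is the order of the torsion of $H_1(Y)$ times the square of the triple cup product.

**Theorem B.** *If $G$ is simply connected of rank $r$ and $b_1(Y)\ge2$, then*

$$\lambda_G(Y)=\pm\,\ell(Y)^r .$$

Rozansky and Witten proposed that a Casson invariant for $G$ should be computed by a sigma model whose target has dimension $4r$ [RW]. For $b_1\ge2$ this leads to a multiple of the $r$th power of Lescop's invariant; see [MM], [HT]. Theorem B proves this prediction, up to sign, for $\lambda_G$.

Several ideas are borrowed. Section 3 is a twisted form of Gęba's equivariant gradient degree [G], with values in a quotient of tom Dieck's Euler ring [tD]. The weights (1.2) are modelled on the tree sums in the wall–crossing formulas of Joyce and Song [JS]. The Lagrangians we use appear, for $SU(2)$, in [MW]. The use of Lefschetz numbers in Section 6 follows Frohman and Nicas [FN] and Donaldson [D].

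The paper is organized as follows.

Section 2 contains the algebra behind the weights. In Section 3 we count invariant Lagrangian intersections graded by real representations.

In Section 4 the splitting formula of [KL] is used to show that the $\rho$–invariant is such a grading. This proves Theorem A.

Sections 5 and 6 prove Theorem B. The first trades the correction terms for a small holonomy around a knot. The second computes the resulting intersection number.

## 2. Euler characteristics of torus actions

Let $T$ be a torus. Let $\mathcal A(T)$ be the real vector space with a basis $e_S$ indexed by the subtori $S\subset T$, and let $\int_T$ be the coefficient of $e_{\{1\}}$. For a closed subgroup $S\subset T$ let $I_S:\mathcal A(S^\circ)\to\mathcal A(T)$ be the inclusion divided by $|\pi_0S|$.

If a $T$–space $X$ is partitioned into finitely many cells $\mathbb R^k\times T/S$, put

$$\langle X\rangle=\sum_{\text{cells}}(-1)^kI_S(1),\qquad 1=e_{S^\circ}\in\mathcal A(S^\circ).$$

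This depends only on the compactly supported Euler characteristics of the orbit type strata of $X/T$. It applies to compact $T$–manifolds and to equivariant vector bundles over them. Passing to a finite equivariant cover multiplies it by the degree.

The orbit space of $T/S\times T/S'$ is the torus $T/SS'$. We therefore define

$$e_Se_{S'}=I_{S\cap S'}(1)\ \text{ if }SS'=T,\qquad e_Se_{S'}=0\ \text{ otherwise.}$$

Then $\langle X\times X'\rangle=\langle X\rangle\langle X'\rangle$, and $\mathcal A(T)$ is a commutative ring with unit $e_T$, graded by codimension. In particular $\langle X\rangle-\chi(X)$ is nilpotent for compact $X$. Restricting an action to a subtorus $S$ gives a ring homomorphism $b\mapsto b|_S$, and

$$e_S\,b=I_S(b|_S).\tag{2.1}$$

For a nonzero weight $w$ let $x_w$ be the class of the unit circle in $\mathbb C_w$. Then $x_w^2=0$ and $\langle\mathbb C_w\rangle=1-x_w$. On products of the $x_w$ the functional $\int_T$ is the one described in the introduction.

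Write $RO_{\mathbb R}(H)$ for the real representation ring of a compact group $H$, tensored with $\mathbb R$. Let $T_H$ be a maximal torus of $H$. If $\nu\in RO_{\mathbb R}(H)$ restricts on $T_H$ to $\nu_0\mathbb R+\sum_{\pm w}\nu_w\mathbb C_w$, put

$$E(\nu)=\exp\Big(-\sum_{\pm w}\nu_wx_w\Big)\in\mathcal A(T_H).$$

This is a polynomial function of $\nu$. For a representation $V$ of a closed subgroup $S\subset T$,

$$\langle T\times_SV\rangle=(-1)^{\dim V}I_S(E(V)).\tag{2.2}$$

An identity which is polynomial in $\nu$ need only be checked on actual representations. We call this *interpolation*.

A critical orbit of an invariant function $f$ is *nondegenerate* if the kernel of the Hessian is its tangent space. Functions all of whose critical orbits are nondegenerate are dense, also relative to a closed set near which this already holds, and they give equivariant handle decompositions [Was]. Write $\operatorname{ind}_Of$ for the negative space of the Hessian, a representation of the stabilizer $S_O$. From (2.2) we obtain the following.

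**Lemma 2.1.** *If $f$ is such a function on a closed $T$–manifold and $\mathcal V$ is an equivariant vector bundle, then*

$$(-1)^{\operatorname{rank}\mathcal V}\langle\mathcal V\rangle=\sum_O(-1)^{\dim\operatorname{ind}_Of}\,I_{S_O}\big(E(\mathcal V_O+\operatorname{ind}_Of)\big).\qquad\square$$

Now let $T$ be a maximal torus of $G$, and let $H\subset G$ be closed. Decomposing $G/H$ into $T$–cells and applying (2.2), we see that $V\mapsto(-1)^{\dim V}\langle G\times_HV\rangle$ extends to a polynomial map

$$u_H:RO_{\mathbb R}(H)\to\mathcal A(T).$$

The Bruhat decomposition shows that (1.1) is the invertible element

$$D_H=\langle H/T_H\rangle\,E(-\tfrac12\mathfrak h)\in\mathcal A(T_H).\tag{2.3}$$

**Proposition 2.2.** *For $\rho\in RO_{\mathbb R}(H)$,*

$$\int_T\frac{u_H\big(-\frac12(\rho+\mathfrak g/\mathfrak h)\big)}{D_G}=\int_{T_H}\frac{E(-\frac12\rho)}{D_H}.$$

*Proof.* We have $u_H(\nu)E(\frac12\mathfrak g)=u_H(\nu+\frac12\mathfrak g)$. By (2.3) and interpolation it therefore suffices to prove, for a representation $V$ of $H$, that

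$$\int_T\frac{\langle G\times_HV\rangle}{\langle G/T\rangle}=\int_{T_H}\frac{\langle V\rangle}{\langle H/T_H\rangle}.\tag{2.4}$$

For an $H$–space $X$ let $\chi_H(X)$ be the sum of $(-1)^k/|S|$ over the cells $\mathbb R^k\times H/S$ with $S$ finite. It is unchanged by induction to a larger group. It equals $\chi_{H^\circ}(X)/|\pi_0H|$, and for a torus it is $\int\langle X\rangle$. Put $X=G/T$, $X'=H/T_H$ and

$$p(k,l)=\frac{\chi_H(V\times X^k\times X'^{\,l})}{\chi(X)^k\chi(X')^l}.$$

For $l\ge1$ and $k\ge0$ the numerator is $\int_{T_H}\langle V\rangle\langle X\rangle^k\langle X'\rangle^{l-1}$. By nilpotence $p$ is a polynomial in this range. The value of that polynomial at $(0,0)$ is the right side of (2.4).

The cells of $V\times X$ have abelian stabilizers, so in the same way $p$ is a polynomial for $k\ge1$ and $l\ge0$. For $l=0$ its numerator is $\int_T\langle G\times_HV\rangle\langle X\rangle^{k-1}$. The value of this polynomial at $(0,0)$ is thus the left side of (2.4). The two polynomials agree for $k,l\ge1$, hence everywhere. $\square$

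## 3. Maslov index and invariant Lagrangian intersections

### 3.1. Gradings

Let $V_0,V_1$ be invariant Lagrangian subspaces of a symplectic representation of a compact group $H$. Rotating $V_1$ by an invariant compatible complex structure produces an invariant Lagrangian $V'$ transverse to both. With respect to $V'$, the space $V_0$ is the graph of the differential of a quadratic form $Q$ on $V_1$, with kernel $V_0\cap V_1$. Its negative space defines a representation $\operatorname{ind}Q$.

Given a continuous family of such pairs, call an $RO_{\mathbb R}(H)$–valued function $\nu$ of the parameter a *Maslov function* if $\nu-\operatorname{ind}Q$ is locally constant. Thus the increments of $\nu$ are equivariant Maslov indices. We use two standard properties of the Maslov index (cf. [CLM2]), applied to each isotypic component.

* **(M1)** The difference of the indices defined by two continuous choices of $V'$ is locally constant.
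* **(M2)** Let $J\subset V_0$ be a continuous family of invariant subspaces with $\dim(J\cap V_1)$ constant. Then the pair and its reduction in $J^\omega/J$ have the same Maslov functions.

If $V_0$ and $V_1$ are oriented, define their *sign* to be $(-1)^{\dim\operatorname{ind}Q}$ times the sign of the projection $V_0\to V_1$ along $V'$. Up to a universal factor this is their intersection sign after a small positive perturbation of $Q$. It therefore does not depend on $V'$.

A *$G$–pair* is a Hamiltonian $G$–manifold $N$ with two invariant Lagrangian submanifolds $L_0,L_1$ in the zero level of the moment map. Deformations are taken within this class, with $N$ fixed. A *piece* is an invariant compact open subset of $L_0\cap L_1$. An orbit in $L_0\cap L_1$ is *nondegenerate* if its tangent space is $TL_0\cap TL_1$.

By the equivariant Weinstein theorem with prescribed complement $V'$, the orbit of a point $x\in L_0\cap L_1$ has a neighborhood modelled on an open subset of $T^*(G\times_{G_x}\text{disc})$, in which $L_0$ and $L_1$ are graphs. The same holds for small deformations. The corresponding 1–forms are closed and invariant, and they annihilate the orbits because the moment map vanishes. Hence their difference is $df$ for an invariant function $f$. At an intersection point, $Q$ is the Hessian of $f$. We call this a *chart*. Applying [Was] in finitely many charts in turn makes all orbits near a piece nondegenerate.

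**Definition 3.1.** A *grading* of an invariant set $C\subset L_0\cap L_1$ assigns to each $x\in C$, equivariantly, a sign $\varepsilon(x)$ and an element $\nu(x)\in RO_{\mathbb R}(G_x)$. We require that $\varepsilon\cdot(-1)^{\dim\operatorname{ind}Q}$ be locally constant, and that $\nu|_H$ be a Maslov function on $C^H$ for every closed subgroup $H$.

Only finitely many orbit types occur near $x$. So in a small chart about $x$ there are $s=\pm1$ and $\kappa\in RO_{\mathbb R}(G_x)$ with

$$\varepsilon(y)=s(-1)^{\dim\operatorname{ind}_yf},\qquad\nu(y)=\kappa|_{G_y}+\operatorname{ind}_yf\tag{3.1}$$

for $y\in C$ in the slice.

If $C$ is compact, these formulas continue the grading to the nearby intersection points of every sufficiently small deformation. Indeed, cover $C$ by finitely many charts, and suppose that two of them disagree at points $y_j$ of deformations tending to zero. We may assume that $y_j\to x\in C$, and that the $y_j$ lie in a slice at $x$ and have the same stabilizer. By (M1) the charts then disagree at $x$, which is false.

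### 3.2. The count

We need a consequence of the fact that generic functions, and all members of a generic path of functions, have isolated critical points [Ce].

**Lemma 3.2.** *Let $\mathcal Z\subset T^*B$ be a countable union of isotropic submanifolds. For generic $h$ the graph of $dh$ meets $\mathcal Z$ in a countable set. For a generic path $h_s$ this holds for all $s$, also if $\mathcal Z$ depends smoothly on $s$.*

*Proof.* Locally enlarge each submanifold to a Lagrangian, and choose a Lagrangian fibration transverse to it and to the graph. Intersection points become critical points of a function, which can be varied arbitrarily by varying $h$. Now use Baire's theorem. $\square$

**Theorem 3.3.** *Let $C$ be a graded piece of a $T$–pair. For sufficiently small deformations whose orbits near $C$ are nondegenerate, the sum*

$$\Lambda(C)=\sum_O\varepsilon(O)\,I_{S_O}\big(E(\nu(O))\big)\in\mathcal A(T)\tag{3.2}$$

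*is independent of the deformation.*

*Proof.* Suppose first that $C$ lies in one chart, with data $f,s,\kappa$. Let $\Omega$ be an invariant neighborhood of $C$ whose closure contains no other critical points of $f$. Two small nondegenerate perturbations of $f$ can be made equal to $f$ near $\partial\Omega$ without creating critical points.

Double the disc of the chart. This gives a closed $T$–manifold containing $\Omega$ and fibering over the central orbit. Extend both perturbations over its complement by the same nondegenerate function. If $\kappa$ is an actual representation, it defines a vector bundle on this manifold. By Lemma 2.1 and (3.1) the two total sums agree, and hence so do the sums over $\Omega$. The case of general $\kappa$ follows by interpolation.

Suppose next that $C/T$ is countable. It is then totally disconnected, so $C$ is a disjoint union of finitely many pieces, each in a chart. The theorem holds for $C$, and the value is unchanged on passing to nearby deformations with the same countability property.

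In general, small deformations of $L_i$ are graphs of closed invariant 1–forms annihilating the orbits. Any two are therefore joined by a path of small deformations. We perturb this path by invariant functions on $L_1$. For each stabilizer $S$ apply Lemma 3.2 to the quotient by $T$ of the set of points of $L_1$ with stabilizer $S$. The result is a path along which the number of intersection orbits near $C$ is always countable. By the preceding paragraph the count is locally constant along it. $\square$

It follows that $\Lambda$ is additive over disjoint pieces and is unchanged by arbitrary small deformations.

**Corollary 3.4.** *Let $C$ be a graded piece along which the intersection is clean, and on which $\varepsilon$ is constant.*

1. *If $\nu$ is given by the fibers of a vector bundle $\mathcal V$, then $\Lambda(C)=\varepsilon(-1)^{\operatorname{rank}\mathcal V}\langle\mathcal V\rangle$.*
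2. *If $C=T\times_SX$ and $\nu$ comes from $RO_{\mathbb R}(S)$, then $\Lambda(C)=\varepsilon I_S(E(\nu)\langle X\rangle)$.*
3. *If $C=G/H$ is a nondegenerate orbit of a graded $G$–pair, then $\Lambda(C)=\varepsilon\,u_H(\nu)$.*

*Moreover $\Lambda(C\times C')=\Lambda(C)\Lambda(C')$ for arbitrary graded pieces.*

*Proof.* Deform by a nondegenerate invariant function on $C$ and apply Lemma 2.1. This gives (1), and (2) and (3) follow by interpolation. For a product, first make both factors nondegenerate. Then apply (1) and interpolation to the products of orbits. $\square$

## 4. Heegaard splittings and the ρ–invariant

Fix an invariant inner product on $\mathfrak g$. Let $F$ be a closed oriented surface of genus $n$ with a marked disc. The representations of the complement of the disc form the manifold $G^{2n}$, with boundary holonomy $\Phi=\prod[a_i,b_i]$. We use the following facts [J], [Hu], [AMM].

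The space $G^{2n}$ is quasi–Hamiltonian. Its 2–form $\sigma$ is obtained by fusion from $n$ copies of the double of $G$, and is invariant under the mapping classes fixing the disc. On a neighborhood $N$ of $\Phi^{-1}(1)$ put $\mu=\log\Phi$. Let $\varpi$ be the radial primitive of the pull–back to $\mathfrak g$ of the Cartan 3–form, with the appropriate sign. Then $\omega=\sigma-\mu^*\varpi$ is symplectic, with moment map $\mu$. At $x\in\mu^{-1}(0)$, the reduction of $T_xN$ by the tangent space of the orbit is $H^1(F;\mathfrak g_x)$ with its cup product form.

The representations which extend over a handlebody form an invariant Lagrangian submanifold. In suitable generators it is $\{b_1=\dots=b_n=1\}\cong G^n$.

**Lemma 4.1.**

1. *Near the product of the zero levels there is an equivariant symplectomorphism $N(F')\times N(F'')\to N(F'\#F'')$ which is the identity on that product.*
2. *Near the zero section there is an equivariant symplectomorphism $T^*G^n\to N$ which is given by $(a,p)\mapsto(a,\exp p)$ on the set where $\operatorname{Ad}_{a_i}p_i=p_i$ for all $i$.*

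*Proof.* In both cases we will have $\omega=\omega_0+m^*\Theta$. Here $m$ is the moment map, for $\omega_0$, of a group containing $G$. The form $\Theta$ is a closed $G$–invariant 2–form whose pull–back to a certain invariant subspace $\mathfrak v$ vanishes.

At a point of $m^{-1}(0)$, a null vector of $\omega_0+s\,m^*\Theta$ is tangent to the orbit of the larger group. It is therefore killed by $dm$, and so it is zero. Moreover $\Theta$ has an invariant primitive vanishing at all points of $\mathfrak v$. Moser's argument now gives a symplectomorphism fixing $m^{-1}(\mathfrak v)$ pointwise.

For (1), the fusion formula gives this description with $m=(\mu',\mu'')$ and $\mathfrak v=0$.

For (2), the double has moment map $(aba^{-1},b^{-1})$, and the corresponding symplectic form is that of $T^*G$, with moment map $(\operatorname{Ad}_ap,-p)$. Indeed the difference of the two forms is basic, and both vanish on the transversal $\{1\}\times\mathfrak t$. So we take

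$$m=(\operatorname{Ad}_{a_1}p_1,-p_1,\dots),\qquad\mathfrak v=\{(y_1,-y_1,\dots,y_n,-y_n)\}.$$

The form $\Theta$ is a sum of copies of $\pm\varpi$ and of fusion terms. It pulls back to zero on $\mathfrak v$, because $\varpi$ is odd and the fusion term vanishes on pairs $(c,c^{-1})$ and $(1,c)$. $\square$

Let $Y=Y_0\cup_FY_1$ be a Heegaard splitting. We obtain a $G$–pair $(N,L_0,L_1)$ with

$$L_0\cap L_1=\operatorname{Hom}(\pi_1Y,G),\qquad T_xL_0\cap T_xL_1=Z^1(\pi_1Y;\mathfrak g_x).$$

Orient the Lagrangians so that the sign at the trivial representation is $+1$. This defines $\varepsilon$.

If $x$ is fixed by $H$, decompose its flat adjoint bundle as $\mathfrak g_x\otimes\mathbb C=\bigoplus_UU\otimes\mathcal F_U$, over the irreducible representations of $H$. Put

$$\rho(x)=\sum_U\rho(Y,\mathcal F_U)\,[U],$$

where $\rho(Y,\mathcal F)$ is the Atiyah–Patodi–Singer invariant of the odd signature operator [APS]. In dimension three conjugate bundles have the same $\rho$–invariant, so $\rho(x)\in RO_{\mathbb R}(H)$. The definition is compatible with restriction to subgroups.

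We recall the splitting formula of Kirk and Lesch [KL, Section 8]. Fix a metric on $F$ and a flat unitary bundle $\mathcal F$ on $Y$. Let $V_i$ be the image of $H^*(Y_i;\mathcal F)$ in $H^*(F;\mathcal F)$. Write it as the graph of a unitary map $\phi(V_i)$ between the eigenspaces of the complex structure defined by the Hodge star, and put

$$m(V_0,V_1)=-\frac1{\pi i}\sum_{\substack{\zeta\in\operatorname{spec}(-\phi(V_0)\phi(V_1)^*)\\ \zeta\ne-1}}\log\zeta .$$

Then

$$\rho(Y,\mathcal F)=\rho(Y_0,\mathcal F)+\rho(Y_1,\mathcal F)+m(V_0,V_1)-m_{\mathrm{triv}},\tag{4.1}$$

where $m_{\mathrm{triv}}$ is the same quantity for the trivial bundle of the same rank. The terms $\rho(Y_i,\mathcal F)$ are defined by Atiyah–Patodi–Singer boundary problems whose kernel is the image of $H^{\mathrm{even}}(Y_i,F;\mathcal F)$ in $H^{\mathrm{even}}(Y_i;\mathcal F)$. For a handlebody this kernel is zero.

The overall sign of $\omega$ is a convention, which the next proof fixes once and for all.

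**Proposition 4.2.** *The sign $\varepsilon$ and the function $\nu(x)=-\frac12\big(\rho(x)+Z^1(\pi_1Y;\mathfrak g_x)\big)$ form a grading.*

*Proof.* Let $\operatorname{sig}Q$ be the positive space of $Q$ minus its negative space. Since $2\operatorname{ind}Q=TL_1-\operatorname{sig}Q-\ker Q$, we must show that $\rho-\operatorname{sig}Q$ is locally constant on $\operatorname{Hom}(\pi_1Y,G)^H$. This set is real algebraic, so it suffices to consider smooth paths in it.

We first arrange that the cohomology of the surface has constant dimension. Choose $y_1,\dots,y_k$ generating a dense subgroup of the centralizer $Z(H)$. Replace $Y$ by $Y\#k(S^1\times S^2)$ and $x$ by $(x,y_1,\dots,y_k)$. The $\rho$–invariant is additive under connected sum by the signature theorem of [APS], so it changes by a constant. By Lemma 4.1(1) the pair of tangent spaces changes by a constant direct summand. Now $H^0(F;\mathfrak g_x)=\mathfrak g^{Z(H)}$ for every $H$–fixed $x$. Hence all cohomology groups of $F$, $Y_0$ and $Y_1$ have constant dimension.

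The boundary conditions in (4.1) therefore vary smoothly. As the kernels vanish, $\rho(Y_i,\mathcal F_U)$ is continuous along the path [KL, Lemma 3.4].

In even degrees $V_0=V_1=H^0$, and there is no contribution to $m$. In degree one, an eigenvalue $e^{i\theta}$ of $\phi(V_0)\phi(V_1)^*$ near $1$ contributes $\operatorname{sign}\theta-\theta/\pi$, and the other eigenvalues contribute continuously. So, up to a universal sign, $m$ differs by a continuous function from the signature of the form which presents $V_0$ as a graph over $V_1$. We choose the sign of $\omega$ to make this sign positive. By (M2), applied to the tangent spaces of the orbits, $\rho-\operatorname{sig}Q$ is continuous.

Finally, in dimension three the derivative of $\rho$ modulo $\mathbb Z$ along a path of connections $A$ is a multiple of $\int\operatorname{tr}(\dot A\wedge F_A)$ [APS]. It vanishes on a flat path. Thus $\rho-\operatorname{sig}Q$ is constant along the path. $\square$

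We define

$$\Lambda_G(Y)=\Lambda(L_0\cap L_1)\in\mathcal A(T),\qquad\lambda_G(Y)=\int_T\frac{\Lambda_G(Y)}{D_G}.\tag{4.2}$$

For a nondegenerate orbit $O=G/H$ of a small $G$–invariant deformation, continue the grading by (3.1) and put $\rho(O)=-2\nu(O)-\mathfrak g/\mathfrak h$. Its weight multiplicities are the numbers $\rho_w(O)$ of the introduction.

**Theorem 4.3.** *The element $\Lambda_G(Y)$ depends only on the oriented manifold $Y$, and*

$$\Lambda_G(Y\#Y')=\Lambda_G(Y)\,\Lambda_G(Y').$$

*The number $\lambda_G(Y)$ is given by the formula of Theorem A.*

*Proof.* For given splittings, the product formula follows from Lemma 4.1(1), Corollary 3.4 and the additivity of $\rho$. The genus one splitting of $S^3$ has one transverse intersection point, with $\varepsilon=1$ and $\nu=0$. Its count is $1$. Hence $\Lambda_G$ is unchanged by stabilization, and the Reidemeister–Singer theorem shows that it is independent of the splitting. The last assertion is Corollary 3.4(3) combined with Proposition 2.2. $\square$

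**Examples 4.4.**

1. We have $D_{SU(2)}=2$, so central representations of a rational homology sphere contribute nothing. For an integral homology sphere, $\lambda_{SU(2)}$ is half the signed count of irreducible points. Up to sign this is Casson's invariant.
2. For a lens space all signs are positive. If $\zeta$ generates the characters of the fundamental group, then
$$\lambda_{SU(2)}(L(p,q))=\tfrac18\sum_{k\bmod p}\rho(L(p,q),\zeta^{2k})=\pm\tfrac p2\,s(q,p),$$
where $s(q,p)$ is the Dedekind sum. This is Walker's value in Lescop's normalization.
3. For a sum of $m$ distinct irreducible representations in $SU(n)$, the stabilizer is abelian and its weights on $\mathfrak g$ are indexed by the edges of the complete graph. The bases among them are the spanning trees, and the common kernel of each basis is the center of $SU(n)$. This gives (1.2).

## 5. Manifolds with $b_1\ge2$, I: removing the reducible representations

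Call a piece $C$ of a $T$–pair *displaceable* if, for every nontrivial subtorus $S$, the pair $(N^S,L_0^S,L_1^S)$ has arbitrarily small deformations with no intersection points near $C^S$.

**Lemma 5.1.** *Let $C$ be a displaceable graded piece, with an invariant neighborhood $\mathcal U$. Suppose we are given $b_{S,c}\in\mathcal A(S)$ for each subtorus $S$ and each component $c$ of $\mathcal U^S$. Assume that these are compatible under restriction, and equal to a fixed number $b_0$ when $S$ is trivial. Then, for a small nondegenerate deformation,*

$$\sum_O\varepsilon(O)\,I_{S_O}\big(E(\nu(O))\,b_O\big)=b_0\,\Lambda(C),\tag{5.1}$$

*where $b_O$ belongs to $S_O^\circ$ and the component containing $O$. Moreover $\Lambda(C)$ is a multiple of $e_{\{1\}}$, and depends on the grading only through $\varepsilon$.*

*Proof.* Write $E(\nu(O))=\sum_Sm_S(O)e_S$. By (2.1) the left side of (5.1) equals

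$$\sum_{S,c}M(S,c)\,I_S(b_{S,c}),\qquad M(S,c)=\sum_{O\subset c}\frac{\varepsilon(O)\,m_S(O)}{|\pi_0S_O|}.$$

The number $m_S(O)$ involves only weights which are trivial on $S$. The sign $\varepsilon$ and the $S$–invariant part of $\nu$ grade $(N^S,L_0^S,L_1^S)$, since the remaining part of each index has even dimension. So $M(S,c)$ is the coefficient of $e_S$ in the count of the piece $C\cap c$ of that pair. By Theorem 3.3 it vanishes for nontrivial $S$.

Taking $b=1$ shows that $\Lambda(C)$ is a multiple of $e_{\{1\}}$, and (5.1) follows. Two gradings $\nu,\nu'$ have locally constant difference on each fixed set. Taking $b=E(\nu'-\nu)$ proves the last assertion. $\square$

**Lemma 5.2.** *Let $L,L'\subset N(F)$ consist of representations which extend over 3–manifolds $X,X'$ having $F$ as a boundary component. If a nonzero class $\gamma\in H_1(F;\mathbb Z)$ vanishes in both $X$ and $X'$, then every piece of $L\cap L'$ is displaceable.*

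*Proof.* Points of $N^S$ have values in $Z(S)$. Choose a character $\zeta:Z(S)\to U(1)$ which is nontrivial on $S$. Then $\zeta(x(\gamma))=1$ on both $L^S$ and $L'^S$. Multiplication by a homomorphism $\pi_1F\to S$ is a $T$–equivariant symplectomorphism of $N^S$ which preserves $\mu$. Apply to $L'^S$ a small such homomorphism whose value on $\gamma$ is not killed by $\zeta$. $\square$

**Corollary 5.3.** *If $b_1(Y)>0$, then $\lambda_G(Y)=\int_T\Lambda_G(Y)/|W|$, where $W$ is the Weyl group of $G$. This number is rational.*

*Proof.* The class $\gamma$ exists by the Mayer–Vietoris sequence, so Lemma 5.1 applies. A $\mathbb Q$–linear retraction $\mathbb R\to\mathbb Q$ turns $\nu$ into a rational grading with the same count. $\square$

From now on $G$ is simply connected and $b_1(Y)\ge2$. The centralizer of an element of $G$ is then connected.

Let $K\subset Y_1$ be the core of a solid torus boundary summand, and assume that $K$ meets a closed oriented surface in $Y$ transversely in one point. Choose generators so that $a_1$ is a longitude and $b_1$ a meridian of $K$. For a small closed 1–form $\beta$ on $T$, regarded as a map $T\to\mathfrak t$, put

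$$L^\beta=\big\{\,(a_1,b_1)\in G\cdot\{(a,\exp\beta(a)):a\in T\},\quad b_2=\dots=b_n=1\,\big\}.$$

We use the coordinates of Lemma 4.1(2). If $h$ is a class function on $G$, then $L^{dh}$ is the graph of $dh(a_1)$. If $\xi\in\mathfrak t$ is regular and $\beta$ is close to $\xi+dh$, then $L^\beta$ is an embedded Lagrangian copy of $G/T\times T\times G^{n-1}$. We orient it so that its projection to $L_1$ has nonnegative Jacobian, which is possible by Weyl's formula.

The points of $L_0\cap L^\beta$ are representations of $\pi_1(Y\setminus K)$. The classes in $H_1(F)$ which vanish in both handlebodies form a group of rank $b_1(Y)$, and they map to multiples of the meridian in $H_1(Y_1\setminus K)$. Since $b_1(Y)\ge2$, Lemma 5.2 applies to all the pairs $(L_0,L^\beta)$.

Call $\xi$ *generic* if $t=\exp\xi$ generates a dense subgroup of $T$. Then all points of $L_0\cap L^\xi$ have finite stabilizer. Otherwise, after conjugation, the representation would take values in $Z(S)$ for a circle $S\subset T$ and would send the meridian to $t$. The meridian is null–homologous in $Y\setminus K$, so every character of $Z(S)$ would vanish on $t$, and hence on $S$. This is impossible.

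There is therefore an ordinary intersection number $I(K,t)$ of $L_0/G$ and $L^\xi/G$ in the orbifold part of $\mu^{-1}(0)/G$. Each point is weighted by the reciprocal of the order of its stabilizer.

**Theorem 5.4.** *For sufficiently small generic $\xi$,*

$$\lambda_G(Y)=\pm\,I(K,t)/|W|.$$

*Proof.* The pair $(L_0,L^\xi)$ need not admit a global grading. We grade it wherever the holonomy along $K$ is nearly constant, and use Lemma 5.1 to compare the choices.

*Step 1: generating families.* Fix $c\in T$ and let $\mathfrak z$ be the Lie algebra of $Z(c)$. The conjugacy class of $c$ has a neighborhood

$$U=G\times_{Z(c)}\{c\exp v:\ v\in\mathfrak z\text{ small}\}.$$

Let $\pi:P\to U$ be the associated bundle with fiber $P_0=(\operatorname{Ad}_G\xi)\cap\mathfrak z$. This fiber is a closed manifold with $\chi(P_0)=|W|$, and its equivariant diffeomorphism type does not depend on the regular element $\xi$.

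The function $\Psi(v,p)=\langle v,p\rangle$ on $P$ is critical along the fiber exactly where $[v,p]=0$, and this locus is cut out transversely. There its differential is the covector $p$. Thus, after multiplying by $G^{n-1}$, the function $\Psi+\pi^*h$ is a generating family for $L^{\xi+dh}$ over $U$. Equivalently, the pair

$$\big(\pi^*L_0,\ \operatorname{graph}d(\Psi+\pi^*h)\big)\tag{5.2}$$

reduces transversely to $(L_0,L^{\xi+dh})$.

For small $\xi$ and $h$, (5.2) is a small deformation of the pull–back of $(L_0,L_1)$. It therefore inherits a grading over any fixed compact subset of $U$. By (M2) this grades $(L_0,L^{\xi+dh})$ there. Corresponding pieces have the same count, as one sees by perturbing $L_0$.

The sign of this grading is the one defined by our orientations. Indeed the ratio of the two is a locally constant function on $L^{\xi+dh}$, so it can be computed where $a_1$ is regular. There the projection to $L_1$ preserves orientation. The fiber Hessian of $\Psi$ has even index, since a maximal torus preserves it and fixes no nonzero vector.

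Choose finitely many such sets $U$, with compact invariant subsets whose interiors cover $G$. Call a piece *short* if its values of $a_1$ lie in one of these interiors. Short pieces of $L_0\cap L^\beta$ can be graded for all $\beta$ sufficiently close to $\xi+dh$. By Lemma 5.1 their counts do not depend on the grading. So whenever $L_0\cap L^\beta$ is a disjoint union of short pieces, it has a well defined total count $\Lambda(\beta)$, which is stable under small changes of $\beta$.

*Step 2: existence of short pieces.* Let $\mathcal Z\subset T\times T$ be the set of pairs which occur as longitude and meridian of a representation of $\pi_1(Y\setminus K)$. It is semialgebraic. Its strata are isotropic, because the cup product vanishes on classes which extend over $Y\setminus K$.

Apply Lemma 3.2 on each open face of the Weyl alcove. For a generic small class function $h$, the holonomy $a_1$ then lies in only countably many conjugacy classes on $L_0\cap L^{dh}$. A countable compact metric space is totally disconnected. Hence $L_0\cap L^{dh}$ is a disjoint union of short pieces $C_j$, and $\Lambda_G(Y)=\sum\Lambda(C_j)$.

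*Step 3: small $\xi$.* Fix this $h$. For $\xi$ sufficiently small, $\Lambda(\xi+dh)$ is the sum of the counts of the pieces $\pi^{-1}(C_j)$ of (5.2) at $\Psi=0$. Perturb $L_0$ so that $C_j$ becomes nondegenerate. Corollary 3.4(2) expresses the count of $\pi^{-1}(C_j)$ as the left side of (5.1), with $b$ the class of the fiber of $\pi$. Thus

$$\Lambda(\xi+dh)=|W|\,\Lambda_G(Y).\tag{5.3}$$

*Step 4: removing $h$.* Perturb the path $\xi+(1-s)dh$ by the differentials of a generic small path of functions on $T$. By Lemma 3.2 each member meets $\mathcal Z$ in a countable set. The intersection is therefore a union of short pieces for every $s$, and $\Lambda$ is constant along the path.

Near the end of the path all stabilizers are finite. A nondegenerate orbit $G/H$ then contributes $\varepsilon\langle G/H\rangle=\varepsilon\,|W|\,e_{\{1\}}/|H|$, and $\varepsilon$ is its intersection sign in the quotient, up to a factor common to all orbits. Hence

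$$\int_T\Lambda(\xi+dh)=\pm|W|\,I(K,t).$$

Combine this with (5.3) and Corollary 5.3. $\square$

## 6. Manifolds with $b_1\ge2$, II: Lefschetz numbers

### 6.1. Cutting along a nonseparating surface

Let $\Sigma\subset Y$ be a connected surface of genus $g\ge1$ dual to the chosen primitive class. The complement splits into two compression bodies $B_0,B_1$, each bounded by $\Sigma$ and by a surface $\Sigma'$ of genus $g+k$. Choose a tube $D\times S^1$ which is vertical in both, and disjoint discs $D_0,D_1\subset D$. Let $\tau_i$ be the part of $D_i\times S^1$ in $B_i$. Then

$$Y_0=(B_0\setminus\tau_0)\cup\tau_1,\qquad Y_1=(B_1\setminus\tau_1)\cup\tau_0$$

is a Heegaard splitting. The core $K$ of $D_0\times S^1$ is the core of a solid torus summand of $Y_1$, and meets $\Sigma$ once. Fix $t$ as in Theorem 5.4.

The character argument used above shows that points of $\Phi^{-1}(t)$ have finite stabilizer, so $t$ is a regular value of $\Phi$. The quotients $\Phi^{-1}(t)/T$ for $\Sigma$ and $\Sigma'$ are compact oriented orbifolds $M$ and $M'$. They are connected [AMM]. The representations extending over $B_i\setminus K$ form an orbifold $\Gamma_i\to M\times M'$, which is a $G^k$–bundle over $M$.

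**Lemma 6.1.** $I(K,t)=\pm\,\Gamma_0\cdot\Gamma_1$.

*Proof.* We pass twice to a submanifold and then to a quotient. Let $m_i$ be the holonomy around $\tau_i$ on the Heegaard surface.

The set $\{m_1=1\}$ contains $L_0$. It is transverse to $L^\xi$, because $t$ is a regular value of $\Phi$ on $\Sigma$. It fibers, with fiber $G$, over the representation space of $\Sigma\#\Sigma'$, and $L_0$ is the preimage of the space $\bar L_0$ of representations of $B_0\setminus\tau_0$. So $I(K,t)$ is the intersection number of $\bar L_0/G$ with $(L^\xi\cap\{m_1=1\})/G$ in the moduli space of $\Sigma\#\Sigma'$.

The second cycle maps into the set where $m_0$ is conjugate to $t$. The first is transverse to this set and meets it in $\Gamma_0$. This set is a $T$–bundle over $M\times M'$, the fiber being the gluing parameter, and the second cycle is its pull–back to $\Gamma_1$. This gives $\Gamma_0\cdot\Gamma_1$.

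All the normal bundles and fibers involved are oriented, and $M$, $M'$, $\Gamma_i$ are connected. The orientations therefore agree up to one overall sign. $\square$

### 6.2. Reduction to homology

We recall the generators of $H^*(M;\mathbb Q)$. Using $\xi=\log t$, the universal bundle extends over the marked disc, with a reduction to $T$ there. Let $\psi_j(c)$ be the slant product of its $j$th basic characteristic class with $c\in H_1(\Sigma)\oplus H_2(\Sigma)$, for $1\le j\le r$. The Atiyah–Bott surjectivity theorem states that these classes and $H^2(BT)$ generate $H^*(M;\mathbb Q)$; see [AB], and [BTW] for the case needed here.

Mapping classes act on the generators through $H_1(\Sigma)$ and preserve the relations. Since $Sp(2g,\mathbb Z)$ is Zariski dense, the action extends to an algebraic action of $Sp(2g,\mathbb C)$ on $H^*(M;\mathbb C)$. It preserves products and integration.

Write $\mathcal L(\phi)$ for the supertrace of $\phi\in Sp(2g,\mathbb C)$. Every irreducible constituent occurs in $(\bigwedge H_1(\Sigma))^{\otimes r}$, so its character is a polynomial of degree at most $r$ in the fundamental characters. Hence there is a homogeneous polynomial $\mathcal P$ of degree $r$, on the space of polynomials $D$ with $D(z)=z^{2g}D(1/z)$, such that

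$$\mathcal L(\phi)=\mathcal P\big(\det(z-\phi)\big).\tag{6.1}$$

**Proposition 6.2.** *With $\Delta$ suitably normalized, $\Gamma_0\cdot\Gamma_1=\pm\,\mathcal P(\Delta)$.*

*Proof.* Identify both compression bodies with a standard one, in which curves $c_1,\dots,c_k$ on $\Sigma'$ are compressed, and let $\Gamma$ be its correspondence. We may assume that they are glued along $\Sigma$ by the identity and along $\Sigma'$ by a mapping class with matrix $A$. Put

$$n(\phi,A)=[\Gamma]\cdot(\phi,A)[\Gamma].$$

This is a regular function on $Sp(2g,\mathbb C)\times Sp(2g+2k,\mathbb C)$, and $\Gamma_0\cdot\Gamma_1=\pm n(1,A)$.

Let $J\subset H_1(\Sigma')$ be spanned by the $c_i$, and let $q:J^\perp\to H_1(\Sigma)$ be the quotient map. If a symplectic matrix $R$ preserves $J$, let $\delta(R)$ be its determinant on $J$ and $\bar R$ the induced map on $H_1(\Sigma)$. We claim that

$$(\bar R,R)[\Gamma]=\delta(R)^r[\Gamma].\tag{6.2}$$

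The equivariant class of $\{1\}\subset G$ has degree $\dim G$ and is annihilated by the $r$ odd generators of $H_G^*(G)$. It is therefore a multiple of their product. So the class of $\Gamma$ in $M'$ is a multiple of $v=\prod_{i,j}\psi_j(c_i)$.

Lift a polynomial $y$ in the generators for $M$ to a polynomial $\tilde y$ in those for $M'$. Since the universal bundle extends over the compression body, $y$ and $\tilde y$ agree on $\Gamma$. Thus $[\Gamma]$ pairs with $y\otimes y'$ to a fixed multiple of $\int_{M'}v\,\tilde y\,y'$. Now $Rv=\delta(R)^rv$, and $v$ annihilates the $\psi_j(c)$ with $c\in J$, which account for the ambiguity of the lift. This proves (6.2).

Let $A_0$ be the mapping class exchanging each $c_i$ with its dual curve. The two copies of $\Gamma$ then meet transversely in $M'$, along $M$. So $n(\phi,A_0)$ is the intersection number of the diagonal with the graph of $\phi$, namely $\pm\mathcal L(\phi)$. This holds for mapping classes, and hence for all $\phi$.

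The matrices $A=R_1^{-1}A_0R_0$, with $R_i$ preserving $J$, form a dense set. For these, putting $\phi=\bar R_1\bar R_0^{-1}$, (6.1) and (6.2) give

$$n(1,A)=\pm\,\mathcal P\big(\delta(R_0)\delta(R_1)\det(z-\phi)\big).\tag{6.3}$$

On the other hand, the Mayer–Vietoris sequence of the infinite cyclic cover and Poincaré duality on the surfaces identify $\Delta$ with the determinant $\Delta_A(z)$ of

$$J^\perp\oplus J^\perp\to H_1(\Sigma')\oplus H_1(\Sigma),\qquad(y,y')\mapsto(Ay-y',\ z\,qy-qy').$$

Substituting $R_0y$ and $R_1y'$ as variables gives $\Delta_A=\pm\delta(R_0)\delta(R_1)\det(z-\phi)$. The signs here and in (6.3) do not depend on $A$. Hence $n(1,A)=\pm\mathcal P(\Delta_A)$ on a dense set, and so for all $A$. $\square$

### 6.3. The evaluation

We use three standard facts about semialgebraic sets.

* If a self–map of a compact set covers the identity of a base, its Lefschetz number is the integral of the fiberwise Lefschetz numbers against the compactly supported Euler characteristic $\chi_c$.
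* A set on which a torus acts without fixed points has $\chi_c=0$.
* The Lefschetz number of a $T$–equivariant self–map of a compact set equals that of its restriction to the $T$–fixed set.

Put $X_c=\{(a,b)\in G^2:[a,b]=c\}$.

**Lemma 6.3.** $\chi(X_t/T)=|W|$.

*Proof.* Project to the $T$–conjugacy class of $b$. The fiber is $\{a:aba^{-1}=tb\}/S$, where $S=T\cap Z(b)$.

Suppose $b\notin T$, so that $\dim S<r$. A nonempty fiber is the quotient of $Z(b)$ by an action of $S$ through left and right translations. The centralizer of $S^\circ$ in $Z(b)\times Z(b)$ is connected, so $\pi_0S$ acts trivially on the cohomology of $Z(b)/S^\circ$. A maximal torus of $Z(b)\times Z(b)$ containing $S^\circ$ has all its orbits of dimension at least $r$. It thus acts on $Z(b)/S^\circ$ without fixed points, and the fiber has Euler characteristic zero.

Suppose $b\in T$. The fiber is nonempty exactly when $t=u(b)b^{-1}$ for some $u\in W$. As $t$ is generic, this forces $\det(1-u)\ne0$, and then there are $\det(1-u)$ solutions $b$.

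Each solution is regular. For if a reflection $s$ fixed $b$, then both $u$ and $us$ would have no fixed vector, although their determinants differ. So $u$ is determined by $b$, and the fiber is a single point. The total is

$$\sum_{u\in W}\det(1-u)=|W|,$$

since $\bigwedge\mathfrak t$ has no $W$–invariants in positive degree. $\square$

**Lemma 6.4.** *Let $\phi=\phi_0\#\mathrm{id}$, where $\phi_0$ is a mapping class in genus $g-1$ and the identity acts on the last handle. Then $\mathcal L(\phi)=|W|\det(1-\phi_0)^r$.*

*Proof.* Let $\Phi_0$ be the product of the first $g-1$ commutators, and put $R_c=\Phi_0^{-1}(c)$. The $T$–conjugacy class of $c=\Phi_0$ is a $\phi$–invariant function on $M$. Its fiber is

$$(R_c\times X)/S,\qquad X=X_{c^{-1}t},\quad S=T\cap Z(c),$$

and $\phi$ acts on the first factor.

Choose a maximal torus $T'$ of $Z(c^{-1}t)$ containing $S^\circ$, and stratify $X$ by $T'$–stabilizers. Consider a stratum whose stabilizer has identity component $S'\ne1$. The torus $S'$ acts on it by multiplying $a$. This action commutes with $T'$, and it has no fixed points modulo $T'$, since it changes the value on $a$ of a character of $Z(S')$. So the quotient of this stratum by $S^\circ$ has $\chi_c=0$. If $c\notin T$, then $S^\circ\ne T'$, and the action of $T'/S^\circ$ gives the same conclusion for the strata with finite stabilizer.

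Suppose $c\notin T$. The Lefschetz number of the fiber is the average, over $s\in\pi_0S$, of that of $s\phi_0\times s$ on $(R_c\times X)/S^\circ$. The centralizer of $S^\circ$ in $Z(c^{-1}t)$ is connected, so this map is homotopic to $s\phi_0\times\mathrm{id}$. Integrate over $X/S^\circ$. The integrand is constant on each stratum, so the result is zero.

Suppose $c\in T$, so that $S=T'=T$. Only strata with finite stabilizer contribute, and finite subgroups of $T$ act trivially on the cohomology of $R_c$. The Lefschetz number of the fiber is therefore $\chi(X/T)$ times that of $\phi_0$ on $R_c^T$. This fixed set is empty unless $c=1$. For $c=1$ it is $T^{2g-2}$, where the Lefschetz number is $\det(1-\phi_0)^r$. Lemma 6.3 finishes the proof. $\square$

*Proof of Theorem B.* The characteristic polynomials of integral symplectic matrices of size $2g-2$ are Zariski dense among monic reciprocal polynomials of that degree. By Lemma 6.4, (6.1) and homogeneity,

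$$\mathcal P\big((z-1)^2D_0(z)\big)=|W|\,D_0(1)^r$$

for every polynomial $D_0$ with $D_0(z)=z^{2g-2}D_0(1/z)$. Since $b_1(Y)\ge2$ we have $\Delta(1)=0$, so $\Delta$ has the form $(z-1)^2D_0$. Theorem 5.4, Lemma 6.1 and Proposition 6.2 now give

$$\lambda_G(Y)=\pm\frac{\mathcal P(\Delta)}{|W|}=\pm\,\ell(Y)^r.\qquad\square$$

**Remark 6.5.** Three points are not settled here.

1. We have not determined the sign in Theorem B.
2. For $b_1=1$ Proposition 6.2 still holds, but the proof of Theorem 5.4 does not apply. In that case $\lambda_{SU(2)}$ is not Lescop's invariant: Corollary 3.4 gives $\lambda_{SU(2)}(S^1\times S^2)=\frac14$.
3. For $n=3$ and $m=2$, formula (1.2) has the form of the Boden–Herald correction. We have not proved in general that $\lambda_G$ agrees with a count of perturbed flat connections.
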